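\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\dist}{\mathsf d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{Universal estimates for stable solutions of semilinear equations\\
under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study stable solutions of $-\Delta u=f(u)$, with $f$ nonnegative,
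nondecreasing and convex, on noncollapsed spaces with Ricci curvature
bounded below. We prove a H\"older estimate in dimensions $n\le9$ and a
Lipschitz estimate in dimensions $n\le6$. The constants are independent
of $f$, and the geometry enters only through lower bounds for curvature
and volume. Both dimension ranges are optimal, and the H\"older exponent
is optimal up to the endpoint. For the Dirichlet problem the H\"older
estimate holds up to the boundary. In particular extremal solutions are
bounded when $n\le9$, which settles Brezis's problem on noncollapsed
$\RCD$ spaces. We also treat unbounded weak solutions and prove a
Liouville theorem.
\end{abstract}

\noindent\textit{2020 Mathematics Subject Classification.}
35B35, 35B65, 35J61, 53C23, 58J05.\par
\noindent\textit{Keywords.} Stable solutions, extremal solutions, Ricci
curvature, metric cones, harmonic replacement.

{\small\tableofcontents}

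\section{Introduction}

Let $n\ge2$, and let $(X,\dist,\m)$ be an $\RCD(-1,n)$ space whose
measure $\m$ is the Hausdorff measure $\mathcal H^n$. We study
\begin{equation}\label{eq}
 -\Delta u=f(u)\qquad\text{in an open set }\Omega\subset X .
\end{equation}
Throughout, $f\in C^1(\R)$ is nonnegative, nondecreasing and convex. A
solution is stable if
\begin{equation}\label{stab}
 \int_\Omega f'(u)\xi^2\dd\m\le\int_\Omega|\nabla\xi|^2\dd\m
 \qquad\text{for every }\xi\in\Lip_c(\Omega).
\end{equation}
The basic examples of $X$ are complete Riemannian $n$-manifolds with
$\mathrm{Ric}\ge-1$. The class also contains their noncollapsed
Gromov--Hausdorff limits, Alexandrov spaces after scaling, and convex
bodies in $\R^n$ with the Neumann Laplacian.

In $\R^n$, Brezis \cite{Br} asked whether the extremal solution of the
Gelfand problem is bounded for $n\le9$ and all convex superlinear $f$.
Exponential and power nonlinearities had been treated by Crandall and
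Rabinowitz \cite{CR}. After the results of Nedev \cite{Ne} for $n\le3$
and Cabr\'e \cite{Ca} for $n\le4$, the question was answered by Cabr\'e,
Figalli, Ros-Oton and Serra \cite{CFRS}, through H\"older estimates
independent of $f$. Huang, Zhou and Zou \cite{HZZ} have since removed the
sign condition from the interior estimate; see also the survey
\cite{ICM}.

Less is known on curved spaces. Castorina and Sanch\'on \cite{CS} reached
dimension nine for radial solutions on rotationally symmetric manifolds.
Erneta \cite{Er1,Er2} extended \cite{CFRS} to operators with Lipschitz
coefficients. His results apply in a chart of a smooth manifold, but the
constants depend on derivatives of the metric, because the equation is
differentiated along $x\cdot\nabla$. A lower Ricci bound controls no such
derivatives, and an $\RCD$ space need not be a manifold. We ask whether
the threshold nine survives in this generality, as the Cheng--Yau
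estimate \cite{CY} for harmonic functions does. We know of no earlier
result in this direction, either on singular spaces or with uniform
constants on smooth manifolds.

The answer is governed by the exponent
\begin{equation}\label{alphan}
 \alpha_n=2-\frac n2+\sqrt{n-1},
\end{equation}
which is known from radial solutions in $\R^n$ \cite{CC,Vi}. One has
$\alpha_n>0$ exactly when $n\le9$, and $\alpha_n>1$ exactly when $n\le6$.

\begin{theorem}[Universal interior estimates]\label{interior}
Let $2\le n\le9$ and $\m(B_1(p))\ge v>0$. Let $u$ be a locally bounded
stable solution of \eqref{eq} in $B_2(p)$. Then, for every
$0<\alpha<\min\{1,\alpha_n\}$,
\begin{equation}\label{holder}
 \|u\|_{C^{0,\alpha}(B_1(p))}\le C\|u\|_{L^1(B_2(p))},
 \qquad C=C(n,v,\alpha).
\end{equation}
If $n\le6$, then \eqref{holder} also holds with $\alpha=1$.
\end{theorem}

Theorem~\ref{weak} removes the assumption of local boundedness.
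Proposition~\ref{sharp} shows that \eqref{holder} fails for $n\ge10$, and
that it fails for $\alpha>\alpha_n$ when $7\le n\le9$.

The second result concerns the Dirichlet problem. Let
$b=\dist(\cdot,X\setminus\Omega)-\dist(\cdot,\Omega)$ be the signed
distance of an open set $\Omega\ne X$. We say that $\Omega$ has
\emph{normal radius at least $\rho_0$} if every $x\in\overline\Omega$
with $b(x)<\rho_0$ lies on a unit-speed curve
$c:[-\rho_0,\rho_0]\to X$ with $b(c(t))=t$. For a smooth domain in a
manifold, this is a lower bound on the normal injectivity radius of the
boundary.

\begin{theorem}[Universal estimate up to the boundary]\label{global}
Let $2\le n\le9$. Let $\Omega$ be bounded, with normal radius at least
$\rho_0\in(0,1]$, and assume $\m(B_1(x))\ge v>0$ for
$x\in\overline\Omega$. Every stable solution
$u\in W^{1,2}_0(\Omega)\cap L^\infty(\Omega)$ of \eqref{eq} satisfies
\[
 \|u\|_{C^{0,\alpha}(\overline\Omega)}\le C\|u\|_{L^1(\Omega)},
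 \qquad C=C(n,v,\rho_0,\alpha),
\]
for every $0<\alpha<\min\{1,\alpha_n\}$.
\end{theorem}

It follows that extremal solutions are bounded on all such domains
(Corollary~\ref{extremal}).

\begin{remark}
Our proof needs the volume lower bound and the convexity of $f$. We do
not know whether the first can be removed, or whether the endpoint
$\alpha=\alpha_n$ is attained for $7\le n\le9$.
\end{remark}

The main tool comes from Xiao's work \cite{X} on the fractional Laplacian
in $\R^n$. There the radial derivative is replaced by the corrected
derivative $Du=\Lambda u-r\partial_ru$, where $\Lambda$ is the
Dirichlet-to-Neumann operator of the ball. Convexity of $f$ takes the
place of the chain rule for $\Lambda$, and a positive average of $Du$
recovers the source $f(u)$.

We observe that this construction does not need the sphere. It needs
only that $e^{-h\Lambda}$ preserves positivity and does not increase
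mass, which is true on the cross-section of every metric cone. We use it
in finite-difference form, so it applies to $W^{1,2}$ solutions on
nonsmooth cones and to nonlinearities with infinite slope. It gives every
decay exponent below $\alpha_n$ for the source. Since $D$ annihilates
harmonic functions, this exponent can exceed one, and that is what yields
the Lipschitz estimate. With a Dirichlet condition on the cross-section,
the same argument gives the boundary estimate, without moving planes or
boundary Pohozaev terms.

To pass from cones to $X$ we use that, at each point, all but a bounded
number of scales are close to a cone. This principle goes back to Cheeger
and Colding \cite{ChCo}, and we count scales as in Cheeger and Naber
\cite{CN}. The compactness argument needs an energy bound for $u$ and an
integrability bound for $f(u)$. In Section~\ref{sec:source} we control
both $\nabla u$ and $f(u)$ in $L^2$ by the $L^1$ norm of $u$, in every
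dimension and without differentiating along any vector field.

\section{Preliminaries}

\subsection{Spaces and solutions}

We refer to \cite{AGS,DG2} for calculus on $\RCD$ spaces. The space
$W^{1,2}_0(\Omega)$ is the closure of $\Lip_c(\Omega)$, its elements are
extended by zero, and $\lip u$ is the pointwise Lipschitz constant. A
solution of \eqref{eq} is a function $u\in W^{1,2}_\loc(\Omega)$ with
$f(u)\in L^1_\loc(\Omega)$ and
$\int\nabla u\cdot\nabla\xi=\int f(u)\xi$ for $\xi\in\Lip_c(\Omega)$.
Until Section~\ref{sec:weak} all solutions are locally bounded. We write
\[
 g=f(u),\qquad V=f'(u).
\]
The class of stable solutions is preserved by $u\mapsto au+a'$ with
$a>0$, and by multiplication of the distance by a constant.

All balls have radius at most one and lie within a fixed distance of a
point whose unit ball has measure at least $v$. Constants depend on $n,v$
and on the exponents named in each statement. We use the following facts.

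\begin{itemize}
\item[(F1)] Let $\Theta(x,r)$ be $\m(B_r(x))$ divided by the volume of the
$r$-ball in the $n$-dimensional space form with $\mathrm{Ric}=-1$. Then
$\Theta(x,\cdot)$ is nonincreasing on $(0,\infty)$ and at most one
\cite{DG2}. Hence $C^{-1}r^n\le\m(B_r(x))\le Cr^n$, and the local maximal
operator $\mathcal M$ is bounded on $L^2$. A local $(1,1)$-Poincar\'e
inequality holds \cite{Ra}.

\item[(F2)] The heat kernel is at most $Ct^{-n/2}$ for $t\le1$ \cite{St}.
There are cutoffs $\eta\in\Lip_c(B_r(x))$ with $0\le\eta\le1$, $\eta=1$ on
$B_{r/2}(x)$ and $|\Delta\eta|\le Cr^{-2}$ \cite[Lemma~3.1]{MN}.

\item[(F3)] If $-\Delta w\le0$ in $B_{2r}(x)$, then
$\sup_{B_r(x)}w\le C\fint_{B_{2r}(x)}w_+$. If $w\ge0$ and $-\Delta w\ge0$
in $B_{4r}(x)$, then $\fint_{B_r(x)}w\le C\inf_{B_r(x)}w$. Functions in
$W^{1,2}_\loc$ with $|\Delta w|\le C(1+|w|)$ are locally bounded. These
follow from (F1) by Moser iteration \cite{BB,St}.

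\item[(F4)] If $\Delta h\in L^\infty(B_r(x))$, then $h$ is locally
Lipschitz and, by \cite{Ji},
\[
 \sup_{B_{r/2}(x)}(|h|+r\lip h)
 \le C\fint_{B_r(x)}|h|+Cr^2\|\Delta h\|_{L^\infty(B_r(x))}.
\]
\end{itemize}

In particular, locally bounded solutions are locally Lipschitz. Since
$V\ge0$, Fatou's lemma extends \eqref{stab} to $W^{1,2}_0(\Omega)$.
Taking $\xi=W_+\eta\in W^{1,2}_0(\Omega)$ with $\eta$ Lipschitz gives
\begin{equation}\label{test}
 \int VW_+^2\eta^2-\int\nabla W\cdot\nabla(W_+\eta^2)
 \le\int W_+^2|\nabla\eta|^2 .
\end{equation}
Taking $\xi=(r-\dist(x,\cdot))_+$ gives a constant $\lambda_0$ with
\begin{equation}\label{Vbound}
 \fint_{B_{r/2}(x)}V<\lambda_0r^{-2}
 \qquad\text{whenever }B_r(x)\Subset\Omega .
\end{equation}

For $s\ge0$ put
$f^*(s)=sf'(s)-f(s)+f(0)=\int_0^s(f'(s)-f'(\tau))\dd\tau\ge0$.
For $K\ge1$, restricting this integral to $(0,s/K)$ and using
$f(s)\le f(0)+sf'(s)$ gives
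\begin{equation}\label{legendre}
 f(s)\le f(0)+sf'(s/K)+Kf^*(s).
\end{equation}

\subsection{Linear regularity}

Define the mean oscillation and the scaled source mass by
\[
 \omega(x,r)=\inf_{a\in\R}\fint_{B_r(x)}|u-a|,\qquad
 m(x,r)=r^2\fint_{B_r(x)}g .
\]

\begin{lemma}[Oscillation and source mass]\label{linear}
Let $-\Delta u=g\ge0$ near $\overline{B_r(x)}$, with $g$ bounded. For
$0<\kappa\le1/2$,
\begin{align}
 m(x,r/2)&\le C\omega(x,r),\label{lin1}\\
 \omega(x,\kappa r)&\le C\kappa\,\omega(x,r)+C\kappa^{-n}m(x,r),
   \label{lin2}\\
 |u(x)|&\le C\fint_{B_r(x)}|u|
     +Cr^2\sup_{\tau\le r}\fint_{B_\tau(x)}g.\label{lin3}
\end{align}
\end{lemma}

\begin{proof}
Testing with the cutoff in (F2) gives \eqref{lin1}. Let $B=B_r(x)$, let
$P_t$ be the heat semigroup, and put
$z=\int_0^{r^2}P_t(g\mathbf1_B)\dd t$. Then
$\|z\|_{L^1}\le r^2\int_Bg$. In $B$ we have
\[
 0\le-\Delta(u-z)=P_{r^2}(g\mathbf1_B)\le Cr^{-2}m(x,r).
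\]
Apply (F4) to $u-z-a$ and add the $L^1$ bound for $z$. This proves
\eqref{lin2}. Now fix $\kappa$ with $C\kappa\le1/2$ and sum \eqref{lin2}
over the radii $r_j=\kappa^jr$. We obtain
$\sum_j\omega(x,r_j)\le C\omega(x,r)+C\sum_jm(x,r_j)$. The means of $u$
over $B_{r_j}(x)$ and $B_{r_{j+1}}(x)$ differ by at most
$C\omega(x,r_j)$, so \eqref{lin3} follows.
\end{proof}

\subsection{Conical scales}

We call a radius $r$ \emph{$\delta$-conical at $x$} if
\[
 r\le\delta\qquad\text{and}\qquad
 \Theta(x,\delta r)-\Theta(x,r/\delta)\le\delta .
\]

\begin{lemma}[Counting scales]\label{count}
Let $\theta,\delta\in(0,1)$ and $R\le1$. At most $J(\theta,\delta)$ of the
radii $r_j=\theta^jR$, $j\ge0$, fail to be $\delta$-conical at $x$.
\end{lemma}

\begin{proof}
The number of $j$ with $r_j>\delta$ and the overlap of the intervals
$(\delta r_j,r_j/\delta)$ are bounded in terms of $\theta,\delta$. The
total variation of $\Theta(x,\cdot)$ is at most one.
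\end{proof}

Suppose that $r_k$ is $\delta_k$-conical at $x_k\in X_k$ and that
$\delta_k\to0$. We call the spaces
$(X_k,\dist_k/r_k,\mathcal H^n,x_k)$ a \emph{conical sequence}. The
following facts hold along a subsequence.

\begin{itemize}
\item[(F5)] The sequence converges in the pointed measured
Gromov--Hausdorff sense to an $\RCD(0,n)$ space $(Y,\mathcal H^n,o)$
\cite{GMS,DG2}. The ratio $\mathcal H^n(B_R(o))/R^n$ is constant, so $Y$
is a metric cone with vertex $o$ over a compact $\RCD(n-2,n-1)$ space
$(Z,\nu)$ \cite{DG1,Ke}. Its measure is $r^{n-1}\dd r\dd\nu$, and
$|\nabla u|^2=u_r^2+r^{-2}|\nabla_Zu|^2$ \cite{Ke,GH}.

\item[(F6)] Functions $u_k$ bounded in $W^{1,2}(B_R(x_k))$ converge
strongly in $L^2$ and weakly in $W^{1,2}$, and the energy is lower
semicontinuous. Each $\xi\in\Lip_c(Y)$ is a strong $W^{1,2}$ limit of
uniformly Lipschitz functions $\xi_k$, supported in any prescribed
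neighborhood of its support. Pairings of strongly and weakly convergent
sequences converge. Strong $L^2$ convergence of $u_k$ implies weak
convergence of the measures $(\mathrm{id},u_k)_\#\mathcal H^n$. See
\cite{AH,GMS}.
\end{itemize}

\section{Harmonic replacement on metric cones}\label{sec:cone}

In this section $Y$ is a cone as in (F5), and balls are centered at $o$.
We treat two cases together. In the \emph{interior case}, $\Sigma=Z$ and
$U=B_1$. In the \emph{Dirichlet case}, $\Sigma$ is a nonempty proper open
subset of $Z$ and $U=(0,1)\times\Sigma$. A function $u\in W^{1,2}(B_1)$ is
\emph{admissible} if $\eta u\in W^{1,2}_0(U)$ for all
$\eta\in\Lip_c(B_1)$. We put $t=\log r$, denote $t$-derivatives by a dot,
and write $\|\cdot\|$ for the norm of $L^2(\Sigma,\nu)$.

\subsection{The corrected derivative}

Let $(\phi_j)$ be an orthonormal basis of eigenfunctions of $-\Delta_Z$
with form domain $W^{1,2}_0(\Sigma)$. Write the eigenvalues as
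$\mu_j(\mu_j+n-2)$ with $\mu_j\ge0$. An admissible function has an
expansion $u=\sum_ju_j(t)\phi_j$, with
\begin{equation}\label{energy}
 \int_{B_1}|\nabla u|^2
 =\sum_j\int_{-\infty}^0
 \bigl(\dot u_j^2+\mu_j(\mu_j+n-2)u_j^2\bigr)e^{(n-2)t}\dd t .
\end{equation}
The functions $r^{\mu_j}\phi_j$ are harmonic in $U$. The
Dirichlet-to-Neumann operator is therefore
\[
 \Lambda\phi_j=\mu_j\phi_j,\qquad
 \Lambda=\sqrt{-\Delta_Z+\beta^2}-\beta,\qquad \beta=\frac{n-2}2 .
\]
This is a Bernstein function of $-\Delta_Z$ that vanishes at zero. By
subordination \cite{SSV}, $e^{-h\Lambda}$ is an average of the heat
operators of $\Sigma$ against a probability measure. Hence it has a
nonnegative symmetric kernel of mass at most one. The mass equals one in
the interior case.

Following \cite{X}, put $Du=\Lambda u-\dot u$. We also use
\[
 M_hu(t)=e^{-h\Lambda}u(t+h),\qquad 0<h<\log(4/3).
\]
Thus $M_hu$ at radius $r$ is the harmonic replacement of $u$ in
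$B_{e^hr}$, evaluated at radius $r$.

If $u$ is admissible and $-\Delta u=g\ge0$ in $U$, with
$g\in L^1_\loc(U)$, then $\int g|\xi|\le\|\nabla u\|_2\|\nabla\xi\|_2$ for
$\xi\in\Lip_c(U)$. So the equation may be tested with any
$\xi\in W^{1,2}_0(U)$.

\begin{lemma}[The corrected derivative and the source]\label{corrected}
Let $u$ be admissible, with $-\Delta u=g\ge0$ in $U$ and
$g\in L^1_\loc(U)$. Put $w=Du$, $w_h=(u-M_hu)/h$ and
$I(t)=e^{(n-2)t}\|w(t)\|^2$.
\begin{enumerate}
\item[(a)] One has $\int_{-\infty}^0I\dd t\le2\int_{B_1}|\nabla u|^2$, and
$w_h\to w$ in $L^2(B_{3/4})$ as $h\to0$. For $\xi\in W^{1,2}_0(U)$
vanishing outside $B_{3/4}$,
\[
 \int\nabla M_hu\cdot\nabla\xi=e^{2h}\int(M_hg)\,\xi .
\]
\item[(b)] One has $w\ge0$. For radial $\eta\in\Lip_c(B_1)$, constant near
$o$,
\begin{equation}\label{gain}
 \int gw\eta^2\dd\m\ge
 \int_{-\infty}^0I\Bigl(\frac{n-2}2\eta^2-\eta\dot\eta\Bigr)\dd t .
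\end{equation}
\item[(c)] In the interior case, $n\fint_Zw(t)\dd\nu=m(o,e^t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound for $I$ follows from \eqref{energy}. Since
$w_h=h^{-1}\int_0^hM_sw\dd s$, strong continuity gives $w_h\to w$. The
function $\xi^h(t)=e^{-h\Lambda}\xi(t-h)$ belongs to $W^{1,2}_0(U)$. By
\eqref{energy} and the symmetry of the kernel,
\[
 \int\nabla M_hu\cdot\nabla\xi
 =e^{-(n-2)h}\int\nabla u\cdot\nabla\xi^h
 =e^{-(n-2)h}\int g\xi^h=e^{2h}\int(M_hg)\xi .
\]
This proves (a).

Suppose next that $g$ is bounded. The equation for $u_j$ factors as
\begin{equation}\label{mode}
 \dot w_j+(\mu_j+n-2)w_j=e^{2t}g_j,\qquad w_j=\mu_ju_j-\dot u_j .
\end{equation}
Integrability of $I$ excludes the homogeneous solutions, so
\begin{equation}\label{duhamel}
 w(t)=\int_{-\infty}^te^{-(t-\tau)(\Lambda+n-2)}e^{2\tau}g(\tau)\dd\tau .
\end{equation}
Thus $w\ge0$, $w$ depends monotonically on $g$, and (c) holds. Multiply
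\eqref{mode} by $w_j\eta^2e^{(n-2)t}$, integrate, discard the term
containing $\mu_j\ge0$, and sum over $j$. This gives \eqref{gain}. There
is no boundary term at $-\infty$, because $\|w(t)\|\le Ce^{2t}$.

For general $g$, let $g^k=\min\{g,k\}$, and let $z_k\in W^{1,2}_0(U)$
solve $-\Delta z_k=g-g^k$. Then $0\le z_k\le z_0$, and
\[
 \int|\nabla z_k|^2=\int(g-g^k)z_k\le\int(g-g^k)z_0\to0 .
\]
So $w^k=D(u-z_k)$ tends to $w$ in $L^2(r^{-2}\m)$. It increases with $k$,
by \eqref{duhamel}. Hence $gw\ge g^kw^k\ge0$, and (b), (c) pass to the
limit.
\end{proof}

\subsection{Stability on cones}

We isolate the properties of a stable solution that survive limits. A
\emph{stable triple} $(u,g,V)$ consists of an admissible $u$ and
nonnegative $g,V\in L^1_\loc(U)$ such that
\begin{align}
 &-\Delta u=g\text{ in }U,\qquad
 \int V\xi^2\le\int|\nabla\xi|^2\quad(\xi\in\Lip_c(U)),\label{triple1}\\
 &g(y)\ge g(x)+V(x)\bigl(u(y)-u(x)\bigr)\label{triple2}
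\end{align}
for all $x,y$ in a subset of $U$ of full measure. In the Dirichlet case
we also require $g\le Vu$.

\begin{proposition}[Weighted estimate]\label{weighted}
Let $(u,g,V)$ be a stable triple, and let $\gamma<\alpha_n$. Then
\[
 \int_{-\infty}^{-\log2}\|Du(t)\|^2e^{-2\gamma t}\dd t
 \le C(n,\gamma)\int_{B_1}|\nabla u|^2 .
\]
\end{proposition}

\begin{proof}
Integrate \eqref{triple2} in $y$ against the kernel of $M_h$. We get
\[
 M_hg\ge(g-Vu)M_h1+VM_hu\ge g-V(u-M_hu).
\]
The last step uses $M_h1=1$ in the interior case. In the Dirichlet case
it uses $M_h1\le1$ and $g\le Vu$.

Let $\eta$ be radial and Lipschitz, constant near $o$, and zero outside
$B_{3/4}$. For $\xi=(w_h)_+\eta^2$, Lemma~\ref{corrected}(a) and
$e^{2h}-1\ge2h$ give
\[
 \int\nabla w_h\cdot\nabla\xi
 =\frac1h\int(g-e^{2h}M_hg)\xi
 \le\int V(w_h)_+^2\eta^2-2\int(M_hg)\xi .
\]
By \eqref{test},
\[
 2\int(M_hg)(w_h)_+\eta^2\le\int w_h^2|\nabla\eta|^2 .
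\]
Bound $M_hg$ from below by $M_h\min\{g,k\}$. Let $h\to0$ and then
$k\to\infty$. Since $w\ge0$, the result is
$2\int gw\eta^2\le\int w^2|\nabla\eta|^2=\int I\dot\eta^2\dd t$. Combining
this with \eqref{gain} gives
\begin{equation}\label{hardy}
 (n-1)\int I\eta^2\dd t\le\int I(\eta+\dot\eta)^2\dd t .
\end{equation}

Put $a=\gamma-2+n/2$. We may assume that $\gamma$ is close to $\alpha_n$,
so that $0<a<\sqrt{n-1}$. Choose $\eta=\max\{r,\varepsilon\}^{-1-a}$ in
$B_{1/2}$, and cut it off in $B_{3/4}\setminus B_{1/2}$. Then
$(\eta+\dot\eta)^2=a^2\eta^2$ for $\varepsilon<r<1/2$, and
$(\eta+\dot\eta)^2=\eta^2\le(n-1)\eta^2$ for $r<\varepsilon$. So
\eqref{hardy} yields
\[
 (n-1-a^2)\int_{\log\varepsilon}^{-\log2}Ie^{-2(1+a)t}\dd t
 \le C\int_{-\infty}^0I\dd t .
\]
The integrand on the left is $\|w\|^2e^{-2\gamma t}$. Let
$\varepsilon\to0$ and use Lemma~\ref{corrected}(a).
\end{proof}

\begin{corollary}[Decay at the vertex]\label{vertex}
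Let $(u,g,V)$ be a stable triple and put $E^2=\fint_{B_1}|\nabla u|^2$.
Let $\gamma<\alpha_n$ and $0<\rho\le1/4$. The following hold with
$C=C(n,\gamma)$.
\begin{enumerate}
\item[(a)] In the interior case, $m(o,\rho)\le CE\rho^\gamma$. If also
$\gamma>0$ and $u$ is continuous, then
$u(o)-\fint_{B_\rho}u\le CE\rho^\gamma$.
\item[(b)] In the Dirichlet case, if $\mu_j\ge1$ for all $j$ and
$0<\gamma<1$, then $(\fint_{B_\rho}u^2)^{1/2}\le CE\rho^\gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Lemma~\ref{corrected}(c) and Proposition~\ref{weighted} give
\[
 \int_0^{1/2}m(o,r)^2r^{-2\gamma}\frac{\dd r}r\le CE^2 .
\]
Since $r^{n-2}m(o,r)$ is nondecreasing, integration over $(\rho,2\rho)$
proves the first bound. The mean of $u(t)$ over $Z$ has derivative
$-\fint_Zw=-m(o,e^t)/n$, which proves the second.

(b) From $\dot u=\Lambda u-w$ and $\Lambda\ge1$ we get
$\frac{\dd}{\dd t}(e^{-t}\|u\|)\ge-e^{-t}\|w\|$. By \eqref{energy} there
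is $t_1\in(-\log4,-\log2)$ with $\|u(t_1)\|\le CE\nu(Z)^{1/2}$. For
$t\le t_1$, the Cauchy--Schwarz inequality and
Proposition~\ref{weighted} give
\[
 e^{-t}\|u(t)\|\le e^{-t_1}\|u(t_1)\|+\int_t^{t_1}e^{-\tau}\|w\|\dd\tau
 \le CE\nu(Z)^{1/2}e^{(\gamma-1)t}.\qedhere
\]
\end{proof}

\section{Source estimates and limits of stable solutions}\label{sec:source}

We return to a general space $X$. The results of this section hold for
all $n\ge2$.

\subsection{An \texorpdfstring{$L^2$}{L2} bound for the source}

Testing stability with $f(u)$ goes back to Nedev \cite{Ne}. In $\R^n$,
Figalli and Franceschini \cite{FF} bound $\int f(u)f'(u)$ by the supremum
of $|u|$. We need a bound in terms of the $L^1$ norm.

\begin{proposition}[Universal source and energy bounds]\label{Ltwo}
If $u$ is a stable solution near $\overline{B_r(x)}$, then
\[
 \fint_{B_{r/2}(x)}\bigl(u^2+r^2|\nabla u|^2+r^4g^2\bigr)
 \le C\Bigl(\fint_{B_r(x)}|u|\Bigr)^2 .
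\]
\end{proposition}

\begin{proof}
Step 1. We claim that, for every $\varepsilon>0$,
\begin{equation}\label{preabsorb}
 \rho^2\Bigl(\fint_{B_\rho}g^2\Bigr)^{1/2}
 \le\varepsilon\rho^2\Bigl(\fint_{B_{10\rho}}g^2\Bigr)^{1/2}
   +C_\varepsilon\fint_{B_{10\rho}}|u|
\end{equation}
for concentric balls with $B_{10\rho}\Subset\Omega$. Rescale so that
$\rho=1$. Put $N=\|u\|_{L^1(B_{10})}$ and $G=\|g\|_{L^2(B_{10})}$. By
(F3), after adding a constant of size at most $CN$, we may assume $u\ge0$
in $B_5$. Monotonicity of $f$ and \eqref{lin1} give $f(0)\le CN$. Applying
\eqref{lin3} at a small radius, together with the maximal theorem, gives
\begin{equation}\label{uL2}
 \|u\|_{L^2(B_2)}\le\tau G+C_\tau N\qquad(0<\tau<1).
\end{equation}

By convexity, $-\Delta g\le Vg$ weakly. To see this, approximate $f$ in
$C^1_\loc$ by smooth convex functions and use the chain rule. Hence
$W=\tau g+u$ satisfies $\Delta W+VW\ge f^*(u)-f(0)$ in $B_5$. Apply
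\eqref{test} with a cutoff supported in $B_2$ and equal to one on $B_1$.
Using \eqref{uL2}, we obtain
\[
 \tau\int_{B_1}gf^*(u)\le f(0)\|W\|_{L^1(B_2)}+C\|W\|_{L^2(B_2)}^2
 \le C\tau^2G^2+C_\tau N^2 .
\]
Thus
\begin{equation}\label{gfstar}
 \int_{B_1}gf^*(u)\le C\tau G^2+C_\tau N^2 .
\end{equation}

Next we show that for every $\kappa\in(0,1)$ there is $K\ge1$ with
\begin{equation}\label{pointwise}
 uf'(u/K)\le\lambda_0u+C\kappa^2\mathcal Mg\qquad\text{in }B_1,
\end{equation}
where $\mathcal M$ uses radii at most one. Fix $y\in B_1$ and put
$\ell=u(y)/K$. We may assume $f'(\ell)>\lambda_0$, and write
$f'(\ell)=\lambda_0\sigma^{-2}$ with $\sigma<1$. By \eqref{Vbound} and
monotonicity of $f'$, some point of $B_\sigma(y)$ has $u<\ell$. So
$\fint_{B_\sigma(y)}u\le C\ell$ by (F3). Applying \eqref{lin3} in
$B_{\kappa\sigma}(y)$ gives
\[
 u(y)\le C\kappa^{-n}K^{-1}u(y)+C\kappa^2\sigma^2\mathcal Mg(y).
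\]
Choose $K=2C\kappa^{-n}$, absorb the first term, and multiply by
$f'(\ell)$. This proves \eqref{pointwise}.

Now multiply \eqref{legendre}, with $s=u$, by $g$ and integrate over
$B_1$. Estimates \eqref{uL2}--\eqref{pointwise} and the maximal theorem
give
\[
 \int_{B_1}g^2\le C(\kappa^2+K\tau)G^2+C_{\kappa,\tau}N^2 .
\]
Choosing first $\kappa$ and then $\tau$ proves \eqref{preabsorb}.

Step 2. We absorb the first term of \eqref{preabsorb} as in \cite{Si}.
Rescale so that $r=1$, and now put $N=\|u\|_{L^1(B_1(x))}$. Let
\[
 S=\sup\bigl\{\rho^{2+n/2}\|g\|_{L^2(B_\rho(y))}:
       \dist(x,y)+20\rho\le7/8\bigr\}.
\]
This is finite because $g$ is locally bounded. For $(y,\rho)$ in this
family, $B_{10\rho}(y)$ is covered by at most $C$ balls $B_{\rho/2}(y')$
with $y'\in B_{10\rho}(y)$, and these balls are again in the family.
Multiplying \eqref{preabsorb} by $\rho^n$ gives
$S\le C\varepsilon S+C_\varepsilon N$. Hence $S\le CN$, and by covering,
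$\|g\|_{L^2(B_{3/4}(x))}\le CN$. Then \eqref{lin3} and the maximal theorem
bound $u$ in $L^2(B_{5/8}(x))$. Testing the equation with $u\eta^2$
bounds $\nabla u$.
\end{proof}

\subsection{Passage to the limit}

The next statement adapts the closedness theorem of
\cite[Theorem~4.1]{CFRS} to varying spaces.

\begin{proposition}[Limits of stable solutions]\label{closed}
Consider a conical sequence with limit $Y$, and an open set $U\subset Y$.
Let $u_k$ be stable solutions, with nonlinearities $f_k$, in sets that
eventually contain a fixed neighborhood of each compact subset of $U$.
Suppose that $u_k\to u$ strongly in $L^2$ and weakly in $W^{1,2}$, locally
in $U$. Then, along a subsequence, $g_k=f_k(u_k)$ converges weakly in
$L^2_\loc(U)$ to some $g\ge0$, and there is $V\ge0$ in $L^1_\loc(U)$ for
which \eqref{triple1} and \eqref{triple2} hold. If $u_k\ge0$ and
$f_k(0)\to0$, then also $g\le Vu$.
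\end{proposition}

\begin{proof}
All bounds below are on relatively compact subsets of $U$. By
Proposition~\ref{Ltwo} and \eqref{Vbound}, $g_k$ is bounded in $L^2$ and
$V_k=f_k'(u_k)$ is bounded in $L^1$. Pass to a weak limit $g$. By (F6),
$-\Delta u=g$.

By Helly's theorem we may assume that $f_k\to F$ pointwise, with values in
$[0,\infty]$. Let $T=\sup\{s:F(s)<\infty\}$. For $s>T$ the measure of
$\{u_k\ge s\}$ is at most $Cf_k(s)^{-2}$, which tends to zero. Hence
$u\le T$ almost everywhere. On $(-\infty,T)$ the function $F$ is convex
and the convergence is locally uniform. If $T$ is finite, redefine $F(T)$
as the left limit of $F$ at $T$.

We claim that $f_k(u_k-\varepsilon)\rightharpoonup F(u-\varepsilon)$ in
$L^2$ for each $\varepsilon>0$. For $\tau<T$, (F6) gives
\[
 f_k(\min\{u_k-\varepsilon,\tau\})\rightharpoonup
 F(\min\{u-\varepsilon,\tau\}).
\]
The truncation changes $f_k(u_k-\varepsilon)$ in $L^1$ by at most
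$\|g_k\|_2\,\m(\{u_k>\tau+\varepsilon\})^{1/2}$. The upper limit of this
quantity in $k$ tends to zero as $\tau\uparrow T$, and the claim follows.

Convexity gives $0\le g_k-f_k(u_k-\varepsilon)\le\varepsilon V_k$. So
$\|g-F(u-\varepsilon)\|_{L^1}\le C\varepsilon$, and therefore $g=F(u)$.
Convexity also gives
$f_k(u_k-\varepsilon)-f_k(u_k-2\varepsilon)\le\varepsilon V_k$. Using the
test functions $\xi_k$ of (F6), we find
\[
 \int\frac{F(u-\varepsilon)-F(u-2\varepsilon)}{\varepsilon}\,\xi^2
 \le\int|\nabla\xi|^2\qquad(\xi\in\Lip_c(U)).
\]
As $\varepsilon\downarrow0$ the quotient increases to $V=F'_-(u)$, the
left derivative. This proves \eqref{triple1} and shows that $V$ is locally
integrable. Inequality \eqref{triple2} is the tangent-line inequality for
$F$. Under the last assumption $F(0)=0$, and the same inequality at the
value zero gives $g\le Vu$.
\end{proof}

\section{Stability and interior regularity}\label{sec:interior}

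In this section $u$ is a stable solution near the closure of each ball
that appears.

\subsection{Decay of the oscillation}

\begin{lemma}[Decay at a conical scale]\label{onestep}
Let $n\ge2$ and $\gamma<\min\{1,\alpha_n\}$. There is $C_\gamma$ with the
following property. For every $\theta\in(0,1/8)$ there is $\delta>0$ such
that
\[
 \omega(x,\theta r)\le C_\gamma\theta^\gamma\omega(x,r)
 \qquad\text{whenever $r$ is $\delta$-conical at $x$.}
\]
\end{lemma}

\begin{proof}
We first claim that, for a constant $C_1$ independent of $\theta$ and for
$\delta$ small,
\begin{equation}\label{mdecay}
 m(x,\tau r)\le C_1\tau^\gamma\omega(x,r)\qquad(\theta\le\tau\le1/8).
\end{equation}
Otherwise there is a conical sequence with solutions $u_k$ that violate
\eqref{mdecay} at some $\tau_k\to\tau$. Normalize them so that
$\omega(x_k,1)=\fint_{B_1(x_k)}|u_k|=1$. By Propositions~\ref{Ltwo} and
\ref{closed}, they converge to a stable triple in $B_{1/2}(o)$ with
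$\fint_{B_{1/2}(o)}|\nabla u|^2\le C$. Weak $L^2$ convergence of $g_k$
gives $m(x_k,\tau_k)\to m(o,\tau)$. Corollary~\ref{vertex}(a), rescaled to
$B_{1/2}(o)$, gives $m(o,\tau)\le C\tau^\gamma$. This is a contradiction
if $C_1>C$.

Since $\gamma<1$, we can fix $\kappa$ in \eqref{lin2} with
$C\kappa\le\kappa^\gamma/2$. Put $\tau_j=\kappa^j/8$ and
$a_j=\tau_j^{-\gamma}\omega(x,\tau_jr)$. As long as $\tau_j\ge\theta$,
\eqref{lin2} and \eqref{mdecay} give $a_{j+1}\le a_j/2+C\omega(x,r)$. So
$a_j\le C\omega(x,r)$ for these $j$. The last of them gives the assertion.
\end{proof}

\begin{theorem}[Decay in all dimensions]\label{decay}
Let $n\ge2$ and let $\alpha<\min\{1,\alpha_n\}$ be real. Then
\[
 \omega(x,r)\le C(r/R)^\alpha\omega(x,R)\qquad(0<r\le R\le1).
\]
\end{theorem}

\begin{proof}
Choose $\alpha<\gamma<\min\{1,\alpha_n\}$, then $\theta$ with
$C_\gamma\theta^\gamma\le\theta^\alpha$, and then $\delta$ from
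Lemma~\ref{onestep}. Put $r_j=\theta^jR$. If $r_j$ is $\delta$-conical,
then $\omega(x,r_{j+1})\le\theta^\alpha\omega(x,r_j)$. At the remaining
indices, use $\omega(x,r_{j+1})\le C\theta^{-n}\omega(x,r_j)$. By
Lemma~\ref{count} there are at most $J(\theta,\delta)$ of them.
\end{proof}

For $n\le9$ we may take $\alpha>0$. Campanato's criterion then gives, for
every constant $a$,
\begin{equation}\label{scaled}
 \|u-a\|_{L^\infty(B_{r/2}(x))}+r^\alpha[u]_{C^{0,\alpha}(B_{r/2}(x))}
 \le C\fint_{B_r(x)}|u-a| .
\end{equation}

\subsection{The Lipschitz estimate}

The loss in Lemma~\ref{onestep} cannot be summed at the exponent one. We
use instead that the source decays faster than linearly when $n\le6$.

\begin{lemma}[An alternative at conical scales]\label{alternative}
Let $2\le n\le6$. There are $\theta,\delta\in(0,1/8)$ and $C$ such that,
whenever $r$ is $\delta$-conical at $x$,
\[
 \omega(x,\theta r)\le\theta\,\omega(x,r)
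 \qquad\text{or}\qquad
 r\lip u(x)\le C\omega(x,r).
\]
\end{lemma}

\begin{proof}
Fix $1<\gamma<\alpha_n$. The value of $\theta$ is chosen below. Suppose
that no $\delta$ and $C$ work for it. Then there is a conical sequence
with solutions $u_k$, normalized as in Lemma~\ref{onestep}, such that
\[
 \omega(x_k,\theta)>\theta,\qquad \lip u_k(x_k)\to\infty .
\]
By \eqref{scaled}, the convergence to the limit $u$ is uniform on
$B_{1/2}$.

Suppose first that $u\le u(o)$ in $B_\theta(o)$. Then
Corollary~\ref{vertex}(a) gives
\[
 \theta\le\limsup_k\omega(x_k,\theta)
 \le\fint_{B_\theta(o)}(u(o)-u)\le C_2\theta^\gamma,
\]
where $C_2$ does not depend on $\theta$. Fix $\theta$ with
$C_2\theta^{\gamma-1}<1$. This case is then impossible.

So $u(y)>u(o)$ for some $y\in B_\theta(o)$. Take $y_k\to y$. There is
$\rho\in(0,1/8)$ such that
$\sup_{B_\rho(x_k)}u_k\le\inf_{B_\rho(y_k)}u_k$ for large $k$. Since $f_k$
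is nondecreasing, \eqref{lin1} gives
\[
 0\le g_k\le\fint_{B_\rho(y_k)}g_k\le C\rho^{-n}
 \qquad\text{in }B_\rho(x_k).
\]
By (F4), $\lip u_k(x_k)$ is bounded, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{interior}]
For $\alpha<\min\{1,\alpha_n\}$, use \eqref{scaled} on balls of radius
$1/4$ centered in $B_{3/2}(p)$.

Let $n\le6$ and $N=\|u\|_{L^1(B_2(p))}$. Fix $x\in B_{3/2}(p)$ and put
$r_j=\theta^j/4$. Let $j_*\le\infty$ be the first index at which $r_j$ is
$\delta$-conical and the second alternative of Lemma~\ref{alternative}
holds. For $j<j_*$, either $\omega(x,r_{j+1})\le\theta\omega(x,r_j)$, or
$j$ is one of at most $J(\theta,\delta)$ exceptional indices. Hence
$\omega(x,r_j)\le CNr_j$ for $j\le j_*$.

If $j_*$ is finite, the second alternative gives $\lip u(x)\le CN$. If
$j_*=\infty$, then \eqref{scaled} bounds the oscillation of $u$ on
$B_{r_j/2}(x)$ by $CNr_j$ for every $j$, with the same conclusion.
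Integrate along geodesics for points of $B_1(p)$ at distance less than
$1/2$, and use the supremum bound for the other pairs.
\end{proof}

\section{Boundary regularity}

We now assume the hypotheses of Theorem~\ref{global} and allow constants
to depend on $\rho_0$. The solution is nonnegative by the maximum
principle, and it is extended by zero. Write
$d(x)=\dist(x,X\setminus\Omega)$. For $x_0\in\partial\Omega$ put
\[
 A(r)=\Bigl(\fint_{B_r(x_0)}u^2\Bigr)^{1/2}.
\]

\begin{lemma}[Boundary energy bound]\label{bdryenergy}
For $r\le\rho_0/4$,
\[
 r^2\fint_{B_{r/2}(x_0)}|\nabla u|^2\le C\bigl(A(r)+r^2f(0)\bigr)^2 .
\]
\end{lemma}

\begin{proof}
Let $x\in\Omega\cap B_r(x_0)$, and let $c$ be the curve through $x$ in the
definition of normal radius. Then $x=c(d)$ with $d=d(x)<r$, and
$B_t(c(t))\subset\Omega$ for $0<t\le\rho_0$. By \eqref{scaled} and (F3),
\[
 u(c(t))\le C\inf_{B_{t/4}(c(t))}u .
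\]
Fix $L\ge1$ and iterate this inequality along $c$. We find $K=K(L)$ such
that $u\ge u(x)/K$ in $B_{t/4}(c(t))$, where $t=\min\{Ld,r\}$. Applying
\eqref{Vbound} in that ball gives
\begin{equation}\label{chain}
 f'(u/K)\le CL^{-2}d^{-2}+Cr^{-2}\qquad\text{in }\Omega\cap B_r(x_0),
\end{equation}
with $C$ independent of $L$.

Let $\eta\in\Lip_c(B_r(x_0))$ be a cutoff equal to one on $B_{r/2}(x_0)$,
and put $\xi=u\eta$. The ball $B_{3d}(x)$ contains $B_d(c(-d))$, on which
$\xi=0$. Telescoping the Poincar\'e inequality therefore gives
$|\xi(x)|\le Cd(x)\mathcal M|\nabla\xi|(x)$ almost everywhere. By the
maximal theorem,
\begin{equation}\label{bhardy}
 \int_\Omega\xi^2d^{-2}\le C\int|\nabla\xi|^2 .
\end{equation}

The equation and \eqref{test} with $W=u$ give, respectively,
\[
 \int|\nabla\xi|^2=\int gu\eta^2+\int u^2|\nabla\eta|^2,\qquad
 \int f^*(u)u\eta^2\le f(0)\int u\eta^2+\int u^2|\nabla\eta|^2 .
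\]
Estimate $g$ by \eqref{legendre}, and use \eqref{chain} and
\eqref{bhardy}. We obtain
\[
 \int|\nabla\xi|^2\le CL^{-2}\int|\nabla\xi|^2
  +CK\int_{B_r(x_0)}\bigl(r^{-2}u^2+f(0)u\bigr).
\]
Fix $L$ large and absorb the first term on the right.
\end{proof}

\begin{lemma}[Boundary decay at a conical scale]\label{bdrystep}
Let $0<\gamma<\min\{1,\alpha_n\}$. There is $C_\gamma$ with the following
property. For every $\theta\in(0,1/8)$ there is $\delta>0$ such that
$A(\theta r)\le C_\gamma\theta^\gamma A(r)$ whenever $r$ is
$\delta$-conical at $x_0$ and $r^2f(0)\le\delta A(r)$.
\end{lemma}

\begin{proof}
Suppose not. Then there is a conical sequence, centered at boundary
points, with solutions $u_k$ such that $A_k(1)=1$, $f_k(0)\to0$ and
$A_k(\theta)>C_\gamma\theta^\gamma$. By Lemma~\ref{bdryenergy} and (F6),
$u_k\to u$ strongly in $L^2(B_{1/2})$ and weakly in $W^{1,2}(B_{1/2})$,
with $\fint_{B_{1/2}}|\nabla u|^2\le C$.

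The rescaled normal curves converge to a line $c$ through $o$. The
rescaled signed distances converge to a $1$-Lipschitz function $b_\infty$
with $b_\infty(c(t))=t$. By the splitting theorem \cite{Gi},
$Y=\R\times Y'$, and the first coordinate $s$ is the Busemann function of
$c$. Letting $t\to\infty$ in
\[
 t-\dist(y,c(t))\le b_\infty(y)\le\dist(y,c(-t))-t
\]
shows that $b_\infty=s$.

A ray issuing from the vertex is preserved by dilations. Hence
$s=r\phi$ for a Lipschitz function $\phi$ on $Z$. Put
$\Sigma=\{\phi>0\}$ and $U=B_{1/2}(o)\cap\{s>0\}$. Since $s$ is harmonic,
$-\Delta_Z\phi=(n-1)\phi$. The existence of this positive solution in
$\Sigma$ implies that the Dirichlet eigenvalues of $\Sigma$ are at least
$n-1$. Equivalently, $\mu_j\ge1$ for all $j$.

The limit $u$ vanishes almost everywhere on $\{s\le0\}$. For
$\eta\in\Lip_c(B_{1/2})$, small translates of $\eta u$ in the direction of
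increasing $s$ have compact support in $U$ and converge to $\eta u$ in
$W^{1,2}$. So $u$ is admissible in $B_{1/2}$. By
Proposition~\ref{closed}, it belongs to a stable triple in the Dirichlet
case. Corollary~\ref{vertex}(b) gives
$\lim_kA_k(\theta)\le C\theta^\gamma$, with $C$ independent of $\theta$.
This is a contradiction if $C_\gamma>C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Put $M=\|u\|_{L^\infty(\Omega)}$. Since $\Omega$ contains a ball of radius
$\rho_0$, \eqref{lin1} gives $f(0)\le CM$. Choose
$\alpha<\gamma<\min\{1,\alpha_n\}$, then $\theta$ with
$C_\gamma\theta^\gamma\le\theta^\alpha$, and then $\delta$ from
Lemma~\ref{bdrystep}. At a $\delta$-conical radius, either that lemma
applies or $A(r)\le\delta^{-1}r^2f(0)$. In both cases
\[
 A(\theta r)\le\theta^\alpha A(r)+Cr^2M .
\]
At the other radii we use $A(\theta r)\le CA(r)$. Iteration and
Lemma~\ref{count} give $A(r)\le CMr^\alpha$ for every boundary point $x_0$
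and all $r\le1$.

Let $x\in\Omega$ with $d=d(x)\le1/2$, and let $x_0$ be a nearest boundary
point. Then $\fint_{B_{d/2}(x)}u\le CA(2d)\le CMd^\alpha$. By
\eqref{scaled},
\[
 u(x)\le CMd^\alpha,\qquad [u]_{C^{0,\alpha}(B_{d/4}(x))}\le CM .
\]
Together with \eqref{scaled} at points where $d>1/2$, this gives
$\|u\|_{C^{0,\alpha}(\overline\Omega)}\le CM$. Consequently there is
$r_*=r_*(n,v,\rho_0,\alpha)>0$ such that
\begin{equation}\label{plateau}
 u\ge M/2\quad\text{on a ball of radius $r_*$ contained in $\Omega$,}
\end{equation}
unless $u=0$. It follows that $M\le C\|u\|_{L^1(\Omega)}$.
\end{proof}

\section{Weak solutions and optimality}\label{sec:weak}

\subsection{Unbounded weak solutions}

The approximation below follows \cite[Section~4]{CFRS}. The final
comparison is that of \cite[Section~8]{X}.

\begin{theorem}[Regularity of weak solutions]\label{weak}
Let $2\le n\le9$. Every stable solution $u\in W^{1,2}_\loc(\Omega)$ of
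\eqref{eq} is locally bounded. In particular, Theorem~\ref{interior}
applies to it.
\end{theorem}

\begin{proof}
Let $B\Subset\Omega$ be a small ball, so that the Dirichlet problem in $B$
is coercive. Let $h\le u$ be the harmonic replacement of $u$ in $B$. Put
\[
 f_k(s)=f(s)-\int_{-\infty}^s(f'(\tau)-k)_+\dd\tau .
\]
Since $f'(\tau)\to0$ as $\tau\to-\infty$, these functions are well
defined. They are nonnegative, nondecreasing, convex, $C^1$ and globally
Lipschitz, and they increase to $f$.

Monotone iteration from $h$, with $u$ as supersolution, gives solutions of
$-\Delta u_k=f_k(u_k)$ with $u-u_k\in W^{1,2}_0(B)$ and
$h\le u_k\le u_{k+1}\le u$. Testing with $u-u_k\ge0$ gives
$\|\nabla u_k\|_{L^2(B)}\le\|\nabla u\|_{L^2(B)}$, and the iterates obey
the same bound. Each $u_k$ is locally bounded by (F3), and it is stable
because $f_k'(u_k)\le f'(u)$. By \eqref{scaled}, the limit $\bar u$ is
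locally bounded. By monotone convergence it solves \eqref{eq} in $B$.

The difference $z=u-\bar u\ge0$ belongs to $W^{1,2}_0(B)$ and has a
nonnegative source. We may therefore test its equation with $z$:
\[
 \int|\nabla z|^2=\int(f(u)-f(\bar u))z\le\int f'(u)z^2
 \le\int|\nabla z|^2 .
\]
Equality holds throughout, so $f$ is affine on $[\bar u(x),u(x)]$ for
almost every $x$. Thus $-\Delta z=f'(\bar u)z$. The coefficient is locally
bounded, and (F3) shows that $z$ is locally bounded.
\end{proof}

\subsection{Optimality}

We use smooth approximations of the classical singular solutions.

\begin{proposition}[Sharpness of the dimensions and exponents]\label{sharp}
Let $X=\R^n$. For $n\ge10$, the supremum of a stable solution is not
controlled as in Theorems~\ref{interior} and \ref{global}. For
$7\le n\le9$, the estimates in these theorems fail for every
$\alpha>\alpha_n$, and in particular for $\alpha=1$.
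\end{proposition}

\begin{proof}
Put $q=|x|^2+\varepsilon$, and note that
$q^{-1}+\varepsilon q^{-2}\le|x|^{-2}$.

For $n\ge10$, the function $u=-\log q$ solves \eqref{eq} with
$f(u)=2(n-2)e^u+4\varepsilon e^{2u}$. Moreover,
\[
 f'(u)=\frac{2(n-2)}q+\frac{8\varepsilon}{q^2}
 \le\frac{2(n-2)}{|x|^2}\le\frac{(n-2)^2}{4|x|^2}.
\]
So $u$ is stable by Hardy's inequality.

For $7\le n\le9$, put $a=\alpha_n\in(0,1)$ and $u=-q^{a/2}$. Then
\[
 -\Delta u=a(n+a-2)q^{a/2-1}+a(2-a)\varepsilon q^{a/2-2}.
\]
The right side is a positive combination of negative powers of $-u$. It
defines a positive increasing convex function $f$, which we extend
affinely above the maximum of $u$. Since $4-a\le n+a-2$,
\[
 f'(u)=\frac{(2-a)(n+a-2)}q+\frac{(2-a)(4-a)\varepsilon}{q^2}
 \le\frac{(2-a)(n+a-2)}{|x|^2}=\frac{(n-2)^2}{4|x|^2}.
\]
Again $u$ is stable.

As $\varepsilon\to0$, these solutions converge in $L^1_\loc$ to
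$-2\log|x|$ and $-|x|^{\alpha_n}$, respectively. Adding constants makes
them vanish on $\partial B_1$. Both assertions follow.
\end{proof}

\section{Extremal solutions and a Liouville theorem}

Assume now that $f(0)>0$ and $f(s)/s\to\infty$ as $s\to\infty$, and
consider
\begin{equation}\label{gelfand}
 -\Delta u=\lambda f(u)\quad\text{in }\Omega,\qquad u\in W^{1,2}_0(\Omega).
\end{equation}
Let $\lambda^*$ be the supremum of the $\lambda$ for which \eqref{gelfand}
has a bounded solution. It is positive, because the solution of
$-\Delta u=1$ in $W^{1,2}_0(\Omega)$ is bounded. For $0<\lambda<\lambda^*$,
monotone iteration gives minimal solutions $u_\lambda$, which increase
with $\lambda$. Their limit as $\lambda\uparrow\lambda^*$ is the extremal
solution $u^*$.

\begin{corollary}[Extremal solutions]\label{extremal}
Let $2\le n\le9$, and let $\Omega$ be a bounded open set with positive
normal radius. Then $\lambda^*<\infty$, and $u^*$ is a bounded solution of
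\eqref{gelfand} at $\lambda=\lambda^*$. It belongs to
$C^{0,\alpha}(\overline\Omega)$ for all $0<\alpha<\min\{1,\alpha_n\}$.
\end{corollary}

\begin{proof}
For $\lambda<\lambda'<\lambda^*$, convexity shows that
$u_{\lambda'}-u_\lambda$ is a positive supersolution of the equation
linearized at $u_\lambda$. Hence $u_\lambda$ is stable. Put
$M_\lambda=\|u_\lambda\|_\infty$. By \eqref{plateau}, \eqref{Vbound} and
\eqref{lin1},
\[
 \lambda f'(M_\lambda/2)\le C,\qquad \lambda f(0)\le CM_\lambda .
\]
Since $f'(s)\to\infty$, the first inequality bounds $M_\lambda$ for
$\lambda$ away from zero. The second then gives $\lambda^*<\infty$. Apply
Theorem~\ref{global} and let $\lambda\uparrow\lambda^*$.
\end{proof}

The last result no longer assumes $f(0)>0$ or superlinearity. For convex
nondecreasing $f$ and $n\le9$, it extends the Euclidean Liouville theorem
of Dupaigne and Farina \cite{DF}. Their theorem also covers bounded-below
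solutions in dimension ten, which our argument does not reach.

\begin{corollary}[A Liouville theorem]\label{liouville}
Let $(X,\dist,\mathcal H^n)$ be an $\RCD(0,n)$ space with
$\mathcal H^n(B_R(p))\ge vR^n$ for all $R>0$. Let $u$ be a locally bounded
stable solution in $X$. Then $u$ is constant under each of the following
conditions, as $R\to\infty$:
\begin{enumerate}
\item[(a)] $n\ge2$ and $\omega(p,R)=O(R^\sigma)$ for some
$\sigma<\min\{1,\alpha_n\}$;
\item[(b)] $2\le n\le9$ and $\sup_{B_R(p)}u_-=O(R^\sigma)$ for some
$0\le\sigma<\min\{1,\alpha_n\}$;
\item[(c)] $2\le n\le6$ and $\sup_{B_R(p)}u_-=o(R)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The hypotheses on $X$ are scale invariant, so all the estimates above hold
at every radius. For (a), choose $\sigma<\alpha<\min\{1,\alpha_n\}$.
Theorem~\ref{decay} gives $\omega(p,r)\le Cr^\alpha R^{\sigma-\alpha}$,
which tends to zero for each fixed $r$.

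Next apply (F3) to $u+\sup_{B_{4R}(p)}u_-$. We get
\[
 \omega(p,R)\le C\Bigl(|u(p)|+\sup_{B_{4R}(p)}u_-\Bigr).
\]
Thus (b) follows from (a). Under (c) we have $\omega(p,R)=o(R)$. The
rescaled Lipschitz estimate then gives $\lip u\le C\omega(p,2R)/R$ in
$B_R(p)$, and the right side tends to zero.
\end{proof}

\end{document}
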